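\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{{\cal L}}
\newcommand{\E}{{\bf E}}
\newcommand{\Prob}{{\bf P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ai}{\operatorname{Ai}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Conformal restriction, Ward identities and the area of self-avoiding loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the area enclosed by the SLE$_{8/3}$ loop of given natural length is distributed as a multiple of the area under a Brownian excursion. This establishes, for the conformally invariant measure on self-avoiding loops, the Airy law and the exact scaling function predicted by Richard, Guttmann and Jensen and by Cardy. The main tool is a Ward identity for multivalued vector fields, which relates one loop to two loops.
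\end{abstract}

\section{Introduction}

The purpose of this paper is to compute the joint distribution of the length and the area of planar self-avoiding loops in the continuum, by means of Ward identities that come from conformal restriction.

Let us first recall where the question comes from. Friedrich and Werner \cite{FW} observed that the restriction property \cite{LSWr} of SLE$_{8/3}$, the conjectured scaling limit of self-avoiding walks, becomes the Ward identity of conformal field theory when it is differentiated. Their work concerns boundary points. It ends by asking for a theory in the bulk, and by stressing that the aim is to understand the statistical models themselves.

Much has been done since. Werner \cite{We} constructed the conformally invariant measure on self-avoiding loops. These loops have a natural length, their $4/3$-dimensional Minkowski content \cite{LR,Zloop}. Ward identities for loop measures were developed in \cite{CP,GQW,BJ}, and bulk correlation functions with a few marked points have been computed, see for instance \cite{ACSW,CJSW}. These results describe the critical theory. To weight a loop of length $L$ and area $A$ by $e^{-sL-gA}$ is to leave criticality in two directions at once, and much less is known there. For the natural length one has moment and tail estimates \cite{RZ,Zhol,Zexp}, but to our knowledge no exact law apart from those dictated by scaling.

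There is however a very precise prediction. Richard, Guttmann and Jensen \cite{RGJ} conjectured in 2001, from exact enumerations and by analogy with staircase polygons, that the area--perimeter scaling function of self-avoiding polygons is the logarithm of an Airy function. The area of a long polygon should then follow the {\em Airy distribution}, the law of the area ${\cal B}$ under a standard Brownian excursion of duration one. Cardy \cite{Ca2} arrived at the same function by a non-rigorous argument based on branched polymers and dimensional reduction. The conjecture has been tested numerically, also on boundaries of random walk loops \cite{Ri1}; see \cite{Ri2} for a review. On the rigorous side, the mean area $\pi/5$ of the filled Brownian loop \cite{GT} gives the counterpart of Cardy's earlier prediction \cite{Ca1} for the first moment.

We prove the conjecture in the continuum. Let $\mu^\#$ be $5/(6\pi)$ times the measure on outer boundaries of Brownian loops, modulo translations. (The factor only serves to simplify the formulae.) By scaling, $\mu^\#(L\in dl)=b\,l^{-5/2}dl$ for a constant $b\in(0,\infty)$, which reflects the unit of length.

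\begin{theorem}\label{main}
Under $\mu^\#$ conditioned on $L=l$, the enclosed area has the law of
$$\frac{l^{3/2}}{(2\pi)^{3/2}\,b}\ {\cal B}.$$
Equivalently, for all $s,g>0$,
\begin{equation}\label{airy}
\int (1-e^{-sL-gA})\,L\,d\mu^\#=-\frac{g}{2\pi}\,\partial_s\log \Ai\Big(\pi\,(4b/g)^{2/3}s\Big).
\end{equation}
\end{theorem}

For example, $\E[A^2\mid L]/\E[A\mid L]^2=10/(3\pi)$. We do not prove that lattice polygons converge to this loop, so the theorem does not settle the lattice version of the conjecture.

The idea of the proof is as follows. Choose two points $x,y$ on the loop according to length, and translate one of the two arcs between them with velocity $i/(\bar x-\bar y)$. The length does not change and the area changes at a constant rate. The measure is formally preserved, except that the two arcs may collide. At a collision, the four strands can be reconnected into two loops. We show that the contact forces for the two ways of connecting them differ exactly by a quarter turn. For two loops, the relative velocity $1/(\bar x-\bar y)$ is divergence-free, so the total collision rate equals a flux at infinity, where the two loops are independent. This gives a closed quadratic equation for the distribution of $(A,L)$.

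The quarter turn is the subject of Section 3. Section 4 provides the expansion needed to cut the loop at $x$ and $y$, and the equation is derived and solved in Section 5. The equation itself is a form of the Riccati equation known for solvable polygon models \cite{Ri2}. The use of a flux is in the spirit of the invariance arguments for branched polymers in \cite{BI,KW}.

\section{Background}

\subsection{The loop measure and its length}

From now on, SLE means SLE$_{8/3}$, and loops are simple and oriented. Let $\mu$ be $5/(6\pi)$ times the image of the Brownian loop measure $\int d^2z\int \frac{dt}{2\pi t^2}\Prob^t_{z,z}$ of \cite{LW} under the outer boundary map, each loop being taken with both orientations. We write $\mu=\mu^\#\otimes d^2z$. The side of the Riemann sphere to the left of $\gamma$ is called $U$, and $A$ is the signed area. Theorem \ref{main} is a statement about the counterclockwise loops. We use the following facts.

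\begin{itemize}
\item A conformal map between two domains of the sphere, simply connected or not, sends the restriction of $\mu$ to the first onto its restriction to the second \cite{We}. In particular, the boundary of the Brownian loop may be seen from any given point instead of $\infty$.
\item A chordal SLE conditioned to stay in a simply connected subdomain, which agrees with the domain near the end-points, is a chordal SLE in this subdomain \cite{LSWr}.
\item The Minkowski content defines a measure $\ell$ on the curve, of total mass $L$. It has no atoms, charges every arc, and is multiplied by $|\varphi'|^{4/3}$ under a conformal map $\varphi$. One has $\mu(d\gamma)\ell(dz)=\mu_z(d\gamma)d^2z$. If one explores a sample of $\mu_z$ from $z$ in both directions up to positive stopping times, then what remains is a chordal SLE in the complement of the explored arc \cite{LR,Zloop}.
\end{itemize}

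\subsection{Two and four legs}

Let $N\in\{2,4\}$, and mark points $e^{i\theta_j}$ on the unit circle with $\theta_1<\dots<\theta_N<\theta_1+2\pi$. For $N=2$, let $\Prob$ be chordal SLE in the disc and $Z=\sin((\theta_2-\theta_1)/2)^{-5/4}$. For $N=4$ there are two patterns, $\{12,34\}$ and $\{23,41\}$, which we call $a=12$ and $a=23$. Then $\Prob_a$ is the law of two independent SLEs conditioned to be disjoint, and $Z_a$ is the product of their two functions $Z$ and of the probability that they are disjoint. The ratio $Z_{23}/Z_{12}$ is conformally invariant.

We need the commutation property \cite{Du,KL}. Grow the four legs up to stopping times at which they are still disjoint. Their distribution under $Z_a\Prob_a$ is then $Z_a$ of the slit domain times a measure that does not depend on $a$, and the remaining curves have the law $\Prob_a$ in the slit domain.

Put $Y=\prod_{j<k}\sin((\theta_k-\theta_j)/2)^{3/4}$ and $G=Y/Z$. The functions $Z$ and $Y$ are eigenfunctions of the radial null-vector operators
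$$\frac43\partial_j^2+\sum_{k\ne j}\Big(\cot\frac{\theta_k-\theta_j}2\,\partial_k-\frac{5}{16\sin^2((\theta_k-\theta_j)/2)}\Big),$$
with eigenvalues $5/48$ and $3(1-N^2)/16$. The difference of these is $\xi_{N/2}$, where
$$\xi_k=(9k^2-1)/12:\qquad \xi_1=2/3,\quad \xi_2=35/12,\quad \xi_3=20/3.$$
Grow the $N$ legs simultaneously with equal weights in the radial Loewner equation, so that the conformal radius at time $t$ is $e^{-t}$, until the time $T_*$ at which a curve is completed. Then $e^{\xi_{N/2}t}G(\theta_t)$ is a local martingale. Girsanov's theorem gives, for $H$ depending on the legs up to time $t$,
\begin{equation}\label{girs}
\E[H;\,T_*>t]=e^{-\xi_{N/2}t}\,G(\theta)\,\E^*[H/G(\theta_t)],
\end{equation}
where under $\Prob^*$ the angles never collide and solve
$$d\theta_j=\sqrt{\frac8{3N}}\,dB_j+\frac2N\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}2\,dt .$$
This is multiradial SLE \cite{HL,HPW}. The mean $\bar\theta$ of the angles is a Brownian motion independent of their differences.

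For $N=4$, the function $G$ is bounded, and by \cite[Theorem 1.1]{Ztwo}, for small $r$,
\begin{equation}\label{green}
\Prob[\hbox{both curves meet }B(0,r)]\le C\,G(\theta)\,r^{35/12}.
\end{equation}
The drift under $\Prob^*$ is minus the gradient of a function whose Hessian is at least the identity on vectors of sum zero. Use a synchronous coupling, followed by a reflection coupling for one unit of time. This shows that the law of the differences at time $t$ is within $Ce^{-t}$ of its stationary law in total variation, whatever the starting point.

For $N=2$, we have $G=\sin^2((\theta_2-\theta_1)/2)$. The process $(\theta_2-\theta_1)/2$ has generator $\frac13(\partial^2+3\cot(\cdot)\,\partial)$, which is one third of the radial Laplacian of the four-sphere, with spectral gap $4/3$. The mode $e^{in\bar\theta}$ decays at rate $n^2/3$. Since the transition density at time one is bounded with respect to the stationary law, the semigroup satisfies, for $t\ge1$,
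\begin{equation}\label{spec}
P_t=\Pi_0+e^{-t/3}\Pi_1+O(e^{-4t/3})\quad\hbox{for the norm }\|u\|=\sup G|u|.
\end{equation}
Here $\Pi_0$ and $\Pi_1$ are the projections onto the constants and onto the span of $e^{\pm i\bar\theta}$.

\subsection{A priori estimates}

We will always have a small parameter $\eps$, and all radii and distances will lie between two fixed powers of it. A set is {\em negligible} if its measure is $O(\eps^n)$ for all $n$. We write $X\prec X'$, or $X=O_\prec(X')$, if for each $a>0$ one has $|X|\le C_a\eps^{-a}X'$, outside a negligible set when $X$ is random. All our integrands have $L^2$ norms bounded by powers of $\eps$, so negligible sets will be discarded without comment.

\begin{lemma}\label{reg}
Under $\mu^\#$ restricted to loops of diameter in $[1,2]$, the variables $L$, $1/L$ and $t^{-2/3}\area\{w:\dist(w,\gamma)\le t\}$ have moments of all orders, uniformly in $t\le10$. Moreover, for loops and for chordal SLE outside a disc, simultaneously for all $z$ and $t\le r$,
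$$\ell(B(z,r))\prec r^{4/3},\qquad \area\{w\in B(z,r):\dist(w,\gamma)\le t\}\prec t^{2/3}r^{4/3}.$$
\end{lemma}

\noindent{\bf Proof.}
Consider SLE from $0$ to $\infty$ in the upper half-plane. By \cite[Theorem 1.1]{RZ}, the probability that it meets all the discs $B(z_k,t_k)$, $k\le n$, is at most $C_n\prod p_k(t_k\wedge l_k)/p_k(l_k)$. Here $l_k=\dist(z_k,\{0,z_1,\dots,z_{k-1}\})$ and $p_k(t)=t^{2/3}\max(t,\operatorname{Im} z_k)^{4/3}$. By Koebe's theorem, the probability that SLE in a domain $D$ meets all the $B(z_k,t)$ is therefore at most
$$C_n\prod_k\min(1,t/d_k)^{2/3},\qquad d_k=\dist(z_k,\partial D\cup\{z_1,\dots,z_{k-1}\}).$$
When $\partial D$ is a circle or a line, integration bounds the $n$-th moment of the above area by $C_n(t^{2/3}r^{4/3})^n$. Fatou's lemma gives the corresponding bound for $\ell$.

If one roots loops at their lowest point, $\mu^\#$ becomes a multiple of the SLE bubble measure \cite{LW,LSWr}. This is the limit as $u\to0$ of $u^{-2}$ times the law of SLE from $0$ to $u$. Apply the estimate of \cite{RZ} with an additional first disc, which expresses that this curve reaches distance $1/4$ and contributes a factor $O(u^2)$. We get the same moment bounds for loops. Scaling and a union bound give the two displayed estimates.

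It remains to treat $1/L$. Stop a sample of $\mu_0$ when its capacity reaches a fixed small value. By \cite[Section 4]{Zloop}, the law of this arc has density $C/G$ with respect to whole-plane SLE$_{8/3}(2)$. For the latter, the angle has a density proportional to $G^{3/2}$, so that $1/G\in L^{3/2}$, and the length of the arc has all negative moments \cite[Section 3.2]{Zhol}. H\"older's inequality concludes.
\qed
\medbreak

In particular, the loops that meet $B(0,r)$ and have diameter at least $R\ge r/4$ have mass $O((r/R)^{2/3})$. Also, loops of bounded length have diameter $\prec1$.

\begin{lemma}\label{arm}
Fix a disc $B_0$, a bounded number of disjoint round annuli with radii $r_j\le R_j/2$, and integers $k_j\in\{1,2,3\}$. Let $\Gamma$ be a loop under $\mu$, or a pair of disjoint loops under $\mu\otimes\mu$. Consider the event that $\Gamma$ avoids $B_0$, that neither loop separates the other from $B_0$, that each loop crosses one of the annuli, and that $\Gamma$ crosses the $j$-th annulus at least $2k_j$ times for every $j$. Its measure is
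$$\prec\prod_j(r_j/R_j)^{\xi_{k_j}}.$$
Moreover, on loops that avoid $B_0$, every moment of the number of crossings of a given annulus of ratio $100$ is $\prec1$.
\end{lemma}

\noindent{\bf Proof.}
Represent each loop as the boundary of a Brownian loop seen from the centre of $B_0$. The Brownian loops avoid $B_0$, and the closed Jordan domains that they fill are disjoint. The mass of the Brownian loops that make exactly $n$ round trips across a given annulus of ratio at least $2$ is $O(1/n)$. It is $O((1-c/\log(1/\eps))^n)$ if they have to avoid $B_0$. So the numbers of Brownian crossings, and the masses involved, are $\prec1$.

If $\Gamma$ crosses an annulus with radii $r<R$ at least $2k$ times, then the intersection of the filled domains with this annulus has $k$ components joining the two circles. Let $V$ be one of them. The Brownian excursions into the annulus that lie in $V$ cover a crossing arc of $\Gamma$. If one of them crosses the annulus, so does a second one, because the path is closed and $V$ contains a crosscut of the Jordan domain that separates the two ends of $V$. Otherwise, for some $t$, an excursion from the outer circle reaches radius $2t$ and one from the inner circle reaches radius $t/2$. In both cases there is a $t$ such that $V$ contains two Brownian crossings of each of the annuli with radii $(r,t/2)$ and $(2t,R)$. This already gives the last statement.

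We sum over the dyadic values of the radii $t$ and over the choice of the crossings, at a cost $\prec1$. Given their end-points and the rest of the loops, the crossings of disjoint annuli are independent Brownian excursions. After shrinking the annuli by a constant factor, their laws are dominated by a multiple of the law with uniform end-points. In each remaining annulus we see $k$ pairs of crossings, with different pairs disjoint (and for $k=1$, the pair does not disconnect the two circles). The exponent of this event is $\xi_k$ \cite{LSW2,LSWa}.
\qed
\medbreak

For a single loop, one can always take for $B_0$ a neighbourhood of infinity, by Lemma \ref{reg}.

The last statement of Lemma \ref{arm} controls windings. Suppose that $\gamma$ avoids given discs around $p$ and $q$. Cover the rest of the sphere by $O(\log(1/\eps))$ discs whose hundredfold dilations avoid $p$ and $q$. The oscillation of $\log((z-p)/(z-q))$ along any arc of $\gamma$ is at most a constant times the sum, over the corresponding annuli, of one plus the number of crossings. Hence it has all moments and is $\prec1$.

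\section{A Ward identity with two loops}

\subsection{Surgery}

Let $B\subset B'$ be concentric discs. Consider the event ${\cal G}$ that exactly two excursions $\alpha,\beta$ of $\Gamma$ away from $\overline B$ reach $\partial B'$. When $\Gamma=(\gamma_1,\gamma_2)$, we require that $\alpha\subset\gamma_1$ and $\beta\subset\gamma_2$. When $\Gamma$ is one loop, we count both labellings. The rest of $\Gamma$ consists of two {\em strands}, which lie in the component $D$ of $B'\setminus(\alpha\cup\beta)$ that contains $B$. This domain is simply connected.

Label the four end-points counterclockwise, in such a way that $\alpha$ joins the first two. The strands have the pattern $12$ if there are two loops, and the pattern $23$ if there is one. Let $Q_1$ and $Q_2$ be the distributions of $(\alpha,\beta)$ for one loop and for two disjoint loops. In this subsection only, loops are unoriented.

\begin{lemma}\label{surg}
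Given $(\alpha,\beta)$, the strands have the law $\Prob_{23}$ in $D$ for one loop, and $\Prob_{12}$ for two loops. There is a constant $\lambda\in(0,\infty)$, independent of $B$ and $B'$, such that
$$dQ_1=\lambda\,\frac{Z_{23}}{Z_{12}}(D)\,dQ_2 .$$
\end{lemma}

\noindent{\bf Proof.}
Some component $I$ of $\partial B'\setminus\Gamma$ has one end $x$ on $\alpha$ and the other end $y$ on $\beta$. It suffices to work on the event that this is true of the component containing a given point $o$, since this event depends only on $(\alpha,\beta)$ and $o$ can run over a countable dense set.

View the loops as boundaries of Brownian loops seen from $o$, and grow $I$ from $o$ in both directions. By \cite{LW}, the Brownian loops that first meet a growing slit at its tip are Brownian bubbles, integrated with respect to half-plane capacity. The same decomposition at the second tip splits a bubble into two excursions between the tips. Map the complement of $I$ onto the half-plane, with $x,y$ sent to $0,1$. Then $\mu$ and $\mu\otimes\mu$ disintegrate over the same measure on $I$, the product of the two capacity elements. Up to universal constants, the fibres are respectively:
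\begin{itemize}
\item the boundary of the restriction sample of exponent $2$ from $0$ to $1$;
\item two independent SLE bubbles at $0$ and $1$, restricted to be disjoint.
\end{itemize}
Again up to constants, these are the limits as $u\to0$ of $u^{-3/2}Z_{23}\Prob_{23}$ and $u^{-3/2}Z_{12}\Prob_{12}$, with the marked points $0,u,1,1+u$. See \cite{WeG,HPW} for the first limit and \cite{LSWr,Zloop} for the second.

For $u>0$, stop the four legs when they reach the image of $\overline B$, and require the remaining curves to stay in the image of $B'$. By commutation and restriction, these curves have the law $\Prob_a$ in $D$, and the two distributions of the legs have the ratio $(Z_{23}/Z_{12})(D)$. Almost surely the limiting curves are nowhere tangent to the two circles. Hence the legs, the event ${\cal G}$ and the marked domain $D$ (in the Carath\'eodory sense) are almost everywhere continuous functions of the curves, and both statements pass to the limit.
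\qed

\subsection{Multivalued vector fields}

Suppose that $v$ is holomorphic near a loop. Let $D_v$ denote the derivative along its flow, and let $\LL_v=\frac12(D_v-iD_{iv})$, which is complex linear in $v$. For a pair of loops, $\LL^{(j)}$ denotes $\LL_1$ acting on $\gamma_j$ alone.

Fix four distinct points $p,q,p',q'$. Let ${\cal C}_1$ be the set of loops with $p,q\in U$. Let ${\cal C}_2$ be the set of pairs whose left sides $U_1\ni p$ and $U_2\ni q$ have disjoint closures. For such a pair we put $U=U_1\cup U_2$, and $A$, $L$ denote the sums over the two loops. Let $\Psi$ be a bounded smooth function, with bounded gradient, of
$$A,\quad L,\quad \dist(p,U^c),\quad \dist(q,U^c),\quad \dist(p',U),\quad \dist(q',U),$$
which vanishes when $L$ is large or when one of the four distances is small. For a loop in its support, define
\begin{equation}\label{vplus}
v(z)=\frac1{2\pi i}\int_{p'}^z\Big(\frac1{w-p}-\frac1{w-q}\Big)dw,
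\end{equation}
where the path lies to the right of $\gamma$. This function is holomorphic near $\gamma$, but its branch depends on $\gamma$. Its flow therefore does not preserve $\mu$, and the defect can be computed exactly.

\begin{proposition}\label{ward}
$\displaystyle\int_{{\cal C}_1}\LL_v\Psi\,d\mu=-i\lambda\int_{{\cal C}_2}\LL^{(1)}\Psi\ d\mu\otimes d\mu .$
\end{proposition}

\noindent{\bf Proof.}
The support of $\Psi$ has finite measure and $\sup_\gamma|v|$ is integrable on it. By dominated convergence, we may multiply $\Psi$ by a cutoff function of $\max_\Gamma|z|$ and assume that the loops stay in a bounded set. Constants in this proof depend on $\Psi$.

\medbreak\noindent{\em Step 1: integration by parts.}
Define the set $P$ of {\em facing pairs} by $P=\gamma_1\times\gamma_2$ on ${\cal C}_2$, and
$$P=\{(z_1,z_2)\in\gamma^2:\ |v(z_1)-v(z_2)-1|<1/2\}\quad\hbox{on }{\cal C}_1 .$$
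Put $d(w)=\inf_P|z_1-z_2+w|$. Let $\chi$ be a smooth non-decreasing function, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Let $\omega$ be a smooth radial probability density supported in the unit disc. For small $\eps$, set
$$X=\eps^{-2}\!\int\chi(d(w)/\eps)\,\omega(w/\eps)\,d^2w,\qquad
J=-\eps^{-3}\!\int\chi(d(w)/\eps)\,(\partial\omega)(w/\eps)\,d^2w .$$
Then $X=0$ if $d(0)\le\eps$, while $X=1$ and $J=0$ if $d(0)\ge4\eps$.

Across a short crosscut, the branch of $v$ jumps by $\pm1$ if the crosscut separates $p$ from $q$ in $U$, and does not jump otherwise. So if $d(0)\ge\eps/2$, then $v$ extends to a single-valued function on the $\eps/4$-neighbourhood of $\gamma$, bounded by a constant depending on $\eps$. For small times its flow is conformal near $\gamma$. Locally in $\gamma$ this flow is a fixed conformal map, so it preserves $\mu$. Hence $\int\LL_v(\Psi X)d\mu=0$.

A facing pair at distance $O(\eps)$ has relative velocity $1+O(\eps)$. Therefore $\LL_vX=J+O(1_{\{d(0)\le5\eps\}})$. Likewise $\int\LL^{(1)}(\Psi X)\,d\mu\otimes d\mu=0$ and $\LL^{(1)}X=J$.

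Let $E_z$ be the event that there is a facing pair in $B(z,11\eps)$. It forces four crossings from this disc to a fixed distance, so on the support of $\Psi$ it has measure $\prec\eps^{35/12}$. Thus $\{d(0)\le5\eps\}$ has measure $\prec\eps^{11/12}$, and it remains to show that
\begin{equation}\label{flux}
\int_{{\cal C}_1}\Psi J\,d\mu+i\lambda\int_{{\cal C}_2}\Psi J\,d\mu\otimes d\mu\longrightarrow0\qquad(\eps\to0).
\end{equation}

\medbreak\noindent{\em Step 2: localization.}
Let
$$H_z=\Big(1-\frac{\inf_P(|z-z_1|+|z-z_2|)}{10\eps}\Big)_+,\qquad F_z=\frac{J\,H_z}{\max(\eps^2/10,\int H_wd^2w)} .$$
Then $J=\int F_z\,d^2z$ and $|F_z|\le C\eps^{-3}1_{E_z}$. We prove (\ref{flux}) with $F_z$ in place of $J$, uniformly in $z$. Each integral is $\prec\eps^{-1/12}$, so we may neglect relative errors $\eps^c$ with $c>1/12$. We use the scales
$$r_1=\eps^{1/4},\qquad r_2=\eps^{3/8},\qquad r_3=\eps^{1/2},\qquad r_4=\eps^{9/10}.$$

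Two parts of $E_z$ can be neglected. The first is the part where ${\cal G}$ fails for $B=B(z,r_2)$ and $B'=B(z,r_1)$. There are then six crossings between these circles, and Lemma \ref{arm} gives an extra factor $(r_2/r_1)^{15/4}$. The second is the part where some facing pair at distance at most $20\eps$ is not contained in $B(z,r_4)$. If this pair is at distance of order $t$ from $z$, we sum over its $(t/\eps)^2$ possible positions and get the bound
$$(t/\eps)^2(\eps/t)^{35/6}\,t^{35/12}=\eps^{35/12}(\eps/t)^{11/12}.$$
The extra factor is $\eps^{11/120}$.

On ${\cal G}$, replace $\Psi$ by the value $\tilde\Psi$ computed from the parts of $\Gamma$, $U$ and $U^c$ outside $B'$. The error is $\prec r_1$ by Lemma \ref{reg}. The function $\tilde\Psi$ depends only on $(\alpha,\beta)$, and it is the same for the two patterns.

The same pairs $(\alpha,\beta)$ occur in the two integrals. Indeed, for one loop, $v$ is almost constant on each strand. The strands face each other exactly when the region between them is a neck of $U$ that separates $p$ from $q$. This means that, for exactly one labelling, the other pattern gives an element of ${\cal C}_2$. With this labelling, $\alpha$ runs from the first end-point to the second, and $v$ increases by $1+O(r_1)$ along it. So the facing pairs near $z$ form a product $S^+\times S^-$ of the two strands, where $S^+$ is the strand $23$ for one loop and the strand $12$ for two loops.

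Now grow the four legs in $D$ towards $z$, as in Section 2.2, until the time $t$ at which the conformal radius is $r_3$. We have $e^{-t}\asymp r_3/r_2$, and $T_*>t$ on $E_z$. Let $\varphi$ map the unit disc onto the remaining domain, with $\varphi(0)=z$ and $\varphi'(0)=r_3$. Define $\tilde F$ like $F_z$, using the parts in $B(z,2r_4)$ of the curves $z+r_3\varphi^{-1}(S^\pm)$, and put $\tilde F=0$ if $T_*\le t$. Again $|\tilde F|\le C\eps^{-3}1_{E_z}$.

The function $F_z$ depends only on the facing pairs at distance at most $10\eps$. Outside the neglected events these lie in $B(z,r_4)$, where points have been moved by $O(r_4^2/r_3)$. Taking the denominator of $F_z$ into account, we get
$$|F_z-\tilde F|\le C\eps^{-3}\,\frac{r_4^2}{r_3\eps}\Big(\frac{r_4}\eps\Big)^2=C\eps^{-3+1/10}.$$
We may therefore replace $\Psi F_z$ by $\tilde\Psi\tilde F1_{\cal G}$.

\medbreak\noindent{\em Step 3: the quarter turn.}
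By Lemma \ref{surg}, the conditional expectation of $\tilde F$ at time $t$ is a function $g_a(\theta_t)$ of the four angles only. By (\ref{green}), $|g_a/G_a|\le C\eps^{-3}(\eps/r_3)^{35/12}$. Rotating the curves by an angle $\phi$ multiplies $\tilde F$ by $e^{-i\phi}$. Hence
$$g_a/G_a=e^{-i\bar\theta}\,\hat g_a,$$
where $\hat g_a$ depends only on the differences of the angles. By the description of $S^+$,
$$(g_{23}/G_{23})(\theta_1,\theta_2,\theta_3,\theta_4)=(g_{12}/G_{12})(\theta_2,\theta_3,\theta_4,\theta_1+2\pi).$$
This relabelling adds $\pi/2$ to $\bar\theta$ and preserves the stationary law of the differences. Consequently $\hat g_{23}+i\hat g_{12}$ has mean zero under that law. By (\ref{girs}) and the mixing estimate,
$$\big|Z_{23}\E_{23}[\tilde F]+iZ_{12}\E_{12}[\tilde F]\big|\le C\,Y\eps^{-3}(\eps/r_2)^{35/12}\,\frac{r_3}{r_2}.$$
Divide by $Z_{12}$ and integrate against $\lambda\tilde\Psi\,dQ_2$. The ratio $Y/Z_{12}$ is bounded, and the relevant $Q_2$-mass is $\prec r_2^{35/12}$. By Lemma \ref{surg}, the localized version of (\ref{flux}) is therefore $\prec\eps^{-1/12+1/8}$, which tends to zero.
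\qed

\section{Expansion near a point of the loop}

From now on the small parameter is called $\delta$. We put $\eta=\delta^\tau$, where $\tau>0$ is a small fixed number. In expressions like $\eta^{-C}$, the constant $C$ never depends on $\tau$. We choose $\tau$ so small that the finitely many terms $\delta^c\eta^{-C}$ with $c>0$ that occur below tend to zero.

We will mark points on the loop by means of dipoles. For complex $x$ and $h\ne0$, define
$$\psi(x,h)=\chi\big(8\dist(x+h,U^c)/|h|\big)\,\chi\big(8\dist(x-h,U)/|h|\big).$$
It vanishes unless the loop passes between $x+h$ and $x-h$, at distance at least $|h|/4$ from both. Let $m(dh)$ be $c_*\delta^{-2/3}$ times the uniform probability on $\{|h|=2\delta\}$ minus the uniform probability on $\{|h|=\delta\}$. The constant $c_*>0$ is fixed in Lemma \ref{mark}. It will be important that {\em $m$ has total mass zero}. Put
$$n(dx)=\Big(\int\psi(x,h)\,m(dh)\Big)d^2x .$$

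Let $\Phi\in C_c^\infty((0,\infty)^2)$, extended by zero. We call {\em test functions} the functions
$$\Theta=\Phi(A,L)\int f\,dn,\qquad\Theta=\Phi(A,L)\int f\,d\ell,\qquad\Theta=\Phi(A,L),$$
where $f$ is supported in $\{\eta/3\le|y|\le3/\eta\}$ and has $C^2$ norm at most $\eta^{-C}$. They vanish on loops of small diameter, and $\Theta\prec\eta^{-C}$.

Suppose that $\gamma$ meets $B(0,s)$. Let $j\ge1$ be the least integer, if there is one, such that exactly one excursion of $\gamma$ away from $\overline B(0,s)$ reaches the circle of radius $2^js$. Remove the part of this excursion between its first and last visits to that circle. We call the remaining arc $\alpha$ the {\em core} of $\gamma$ at scale $s$, and we denote by $\sigma_s$ its distribution under $\mu$.

Given $\alpha$, the removed part is a chordal SLE in the unbounded component $\Omega$ of the complement of $\alpha\cup\overline B(0,s)$. To see this, root the loop according to $\ell$ on $B(0,s)$, divided by $\ell(B(0,s))$, which depends only on $\alpha$. For each $j$, the arc $\alpha$ is obtained by exploring both ways up to the exit times of $B(0,2^js)$. The event that $j$ is the least integer consists of a condition on $\alpha$ and of the condition that the rest avoids $\overline B(0,s)$. The claim now follows from the Markov and restriction properties.

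Let $\varphi(w)=w+w_0+O(1/w)$ map $\{|w|>\rho\}$ onto $\Omega$, with the removed part running from $\varphi(\rho e^{i\theta_1})$ to $\varphi(\rho e^{i\theta_2})$. Thus $\rho$ and $\theta$ are functions of $\alpha$. We have $\rho\asymp2^js$, and Lemma \ref{arm} gives
\begin{equation}\label{tail}
\sigma_s(\rho\ge r)\prec(s/r)^{35/12}.
\end{equation}

\begin{proposition}\label{expand}
For each test function $\Theta$ there are numbers $c_0,c_\pm,c'_\pm\prec\eta^{-C}$ with the following property. Let $s\ge\delta$, and let $O$ be a function of the core that is bounded by a power of $\delta$ and vanishes for $\rho>\eta^2$. Then
$$\int O\,\Theta\,d\mu=\int O\,G\,\big(c_0\rho^{2/3}+c_+\rho e^{i\bar\theta}+c_-\rho e^{-i\bar\theta}\big)d\sigma_s+O_\prec\Big(\eta^{-C}\!\int|O|\rho^{5/3}d\sigma_s\Big).$$
If $O$ is odd under reversal of the orientation, then
$$\int O\,\Theta\,d\mu=\int O\,G\,\big(c'_+\rho e^{i\bar\theta}+c'_-\rho e^{-i\bar\theta}\big)d\sigma_s+O_\prec\Big(\eta^{-C}\!\int|O|\rho^{2}d\sigma_s\Big).$$
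For $\Theta=\Phi(A,L)$, one may replace $\eta$ by a small constant.
\end{proposition}

\noindent{\bf Proof.}
Let $E$ be a chordal SLE from $\rho e^{i\theta_1}$ to $\rho e^{i\theta_2}$ outside $B(0,\rho)$, closed by a chord, and let $W(\rho,\theta;f)=\E[\Theta(E)]$. The probability that $E$ reaches a fixed distance is $O(\rho^{2/3})$, so $W\prec\eta^{-C}\rho^{2/3}$.

We first compare $E$ with a loop $\gamma$ made of $\varphi(E)$ and of an arc outside $\Omega$. Since $0\notin\Omega$, we have $|w_0|\le2\rho$, and for $|w|\ge2\rho$,
$$\varphi(w)=w+w_0+O(\rho^2/|w|),\qquad\varphi'(w)=1+O(\rho^2/|w|^2).$$
Suppose that $\Phi$ is non-zero for one of the two loops. By Lemma \ref{reg} and summation over dyadic annuli, their lengths and areas differ by $O_\prec(\rho^{4/3})$. For $|w|\ge\eta/4$, the function $\psi(\varphi(w),h)$ for $\gamma$ differs from $\psi(w,h)$ for $E$ by $O(\rho^2/\eta^2)$, and both vanish unless $\dist(w,E)\le3\delta$. So $\int f\,dn$ for $\gamma$ equals $\int f(\cdot+w_0)\,dn$ for $E$, up to $O_\prec(\eta^{-C}\rho^2)$. The same holds with $\ell$ in place of $n$. Hence
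\begin{equation}\label{comp}
\E[\Theta(\gamma)\mid\alpha]=W(\rho,\theta;f(\cdot+w_0))+O_\prec(\eta^{-C}\rho^2).
\end{equation}

The same comparison applies to $E$ itself, after its two legs have been grown towards infinity for a time $t\in[1,2]$. If it is completed before that time, then $\Theta(E)=0$. Put $u=W/(\rho^{2/3}G)$. By (\ref{girs}),
\begin{equation}\label{rec}
u(\rho,\theta;f)=\E^*\big[u(e^t\rho,\theta_t;f(\cdot+w_0))\big]+O_\prec(\eta^{-C}\rho^{4/3})
\end{equation}
in the norm of (\ref{spec}), with a random $w_0=O(\rho)$. Since $u$ is linear in $f$, dropping $w_0$ costs $O_\prec(\eta^{-C}\rho)$.

Let $\rho_j=\eta^2e^{-j}$ for $j\ge0$, down to $\rho_j\asymp\delta$. We have shown that $u(\rho_j)=P_1u(\rho_{j-1})+e_j$ with $\|e_j\|\prec\eta^{-C}\rho_j$. Put $e_0=u(\rho_0)$. Then $u(\rho_k)=\sum_{j\le k}P_{k-j}e_j$. We insert (\ref{spec}) and extend the sums to all $j$, which gives
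\begin{equation}\label{sol}
u(\rho)=\sum_j\Pi_0e_j+\rho^{1/3}\sum_j\rho_j^{-1/3}\Pi_1e_j+O_\prec(\eta^{-C}\rho)
\end{equation}
for $\rho=\rho_k$. One more use of (\ref{rec}) gives it for all $\rho\in[\delta,\eta^2]$. Together with (\ref{comp}), this proves the first formula.

Reversal acts on the angles by $(\theta_1,\theta_2)\mapsto(\theta_2,\theta_1+2\pi)$. It preserves $\sigma_s$, $\rho$, $w_0$ and $G$, and it commutes with (\ref{rec}). If $O$ is odd, only the odd part $u^-$ of $u$ contributes. By (\ref{sol}), $\|u^-(\rho)\|\prec\eta^{-C}\rho^{1/3}$. The proof of this bound used only the $C^1$ norm of $f$, so it also applies to $(f(\cdot+w_0)-f)/\rho$, uniformly in $w_0=O(\rho)$. For the odd part, dropping $w_0$ therefore costs only $O_\prec(\eta^{-C}\rho^{4/3})$ in (\ref{rec}), and $O_\prec(\eta^{-C}\rho^2)$ in (\ref{comp}). Repeating the summation with this better bound gives the second formula, because $\Pi_0$ kills odd functions.

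When there is no $f$, the induction can start from a small constant $\rho_0$.
\qed
\medbreak

A first consequence is that the dipoles measure length.

\begin{lemma}\label{mark}
One can choose $c_*$ so that, for all test functions,
$$\int\!\!\int\psi(0,h)\,\Theta\,m(dh)\,d\mu=\int\frac{\ell(B(0,\delta))}{\pi\delta^2}\,\Theta\,d\mu+o(1).$$
If $\Theta=\Phi(A,L)$ and $\int L\Phi\,d\mu^\#=0$, then $c_0\prec\delta$.
\end{lemma}

\noindent{\bf Proof.}
Apply Proposition \ref{expand} to the average of $\psi(0,h)$ over a circle, with $s=2|h|$, and to $\ell(B(0,\delta))$, with $s=\delta$. The loops with no core, or with $\rho>\eta^2$, have four long crossings and contribute $\prec\eta^{-C}\delta^{9/4}$. The terms $c_\pm$ vanish by rotation invariance. By scaling and (\ref{tail}), the two sides are equal to
$$c_0\,c_*(2^{2/3}-1)\int\psi(0,1)\,G\rho^{2/3}d\sigma_2\qquad\hbox{and}\qquad \frac{c_0}\pi\int\ell(B(0,1))\,G\rho^{2/3}d\sigma_1,$$
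up to $O_\prec(\eta^{-C}\delta)$. Both integrals are positive and finite, and this determines $c_*$. For $\Theta=\Phi(A,L)$, the error is $O_\prec(\delta)$, and the right-hand integral in the lemma is exactly $\int L\Phi\,d\mu^\#$.
\qed

\section{The quadratic equation}

Let $\nu$ be the image under $\zeta=(A,L)$ of the measure $L\,d\mu^\#$ on counterclockwise loops. Write $\tilde\Phi(\zeta_1,\zeta_2)=\Phi(\zeta_1+\zeta_2)-\Phi(\zeta_1)-\Phi(\zeta_2)$.

\begin{proposition}\label{ric}
For all $\Phi\in C_c^\infty((0,\infty)^2)$,
\begin{equation}\label{quad}
\int L\,\partial_A\Phi\,d\nu=-2\pi\lambda\int\!\!\int\tilde\Phi\ d\nu\,d\nu .
\end{equation}
\end{proposition}

It is enough to prove this when $\int\Phi\,d\nu=0$. Indeed, the difference of the two sides is then a constant times $\int\Phi\,d\nu$ for all $\Phi$. Replacing $\Phi$ by $\Phi(t^{3/2}A,tL)$ multiplies this difference by $t$ and $\int\Phi\,d\nu$ by $t^{1/2}$, so the constant is zero. We assume that $\int\Phi\,d\nu=0$ in the next three subsections, which contain the proof.

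\subsection{Translating an arc}

Take two dipoles, $p=x+h$, $p'=x-h$ and $q=y+h'$, $q'=y-h'$. Put
$$\Psi=\Phi(A,L)\,\psi_x\psi_y,\qquad\psi_x=\psi(x,h),\quad\psi_y=\psi(y,h').$$
For two disjoint loops, let $\varsigma=1$ if their left sides are disjoint, $\varsigma=-1$ if their right sides are disjoint, and $\varsigma=0$ otherwise. In the first two cases, $U$ is respectively the union and the intersection of the left sides. For pairs, we include in $\psi_x$ the indicator that $\gamma_1$ separates $p$ from $p'$, and in $\psi_y$ the indicator that $\gamma_2$ separates $q$ from $q'$. These functions are still Lipschitz in $x$ and $y$.

Let $v^+$ be the field (\ref{vplus}). Let $v^-$ be the field obtained by exchanging left with right and $(p,q)$ with $(p',q')$, and put $v=v^+-v^-$. Up to a constant, and away from the dipoles, $v$ is close to the indicator of the arc from $x$ to $y$. Note that
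$$v^+(q')=v^-(q)=-\frac1{2\pi i}\int_p^q\!\!\int_{p'}^{q'}\frac{dw\,dz}{(z-w)^2},$$
with one path on each side of the loop. So exchanging the two dipoles changes $v$ exactly into $-v$.

Let $k(r)=\chi(2r/\eta)(1-\chi(2\eta r))$ and $K(u)=k(|u|)/\bar u$. Then $\partial K=k'(|u|)/(2|u|)$. It has a {\em near part}, supported in $\eta\le|u|\le2\eta$, and a {\em far part}, supported in $1/\eta\le|u|\le2/\eta$. The integral of the far part is $-\pi$. Below, $K$ stands for $K(x-y)$.

Let $\langle\cdot\rangle_1$ denote integration against $m(dh)m(dh')\,d^2y\,d\mu$ with $x=0$. Let $\langle\cdot\rangle_2$ be the same with $\mu\otimes\mu$ on disjoint pairs. By translation invariance, we may instead fix $y=0$, or integrate over both $x$ and $y$ and take the configurations modulo translations. Apply Proposition \ref{ward} to $v^+$, apply it to $v^-$ with the orientations reversed, and subtract. This gives
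\begin{equation}\label{exact}
\langle K\,\LL_v\Psi\rangle_1=-i\lambda\,\langle\varsigma K\,\LL^{(1)}\Psi\rangle_2 .
\end{equation}
We now let $\delta\to0$ on each side.

\subsection{The one-loop terms}

We show that the left-hand side of (\ref{exact}) tends to $\frac1{2i}\int L\,\partial_A\Phi\,d\nu$.

Consider first the term in which $\LL_v$ acts on $\Phi$. On the loop, $|v'(z)|$ is at most a constant times $\delta(\delta+|z-x|)^{-2}+\delta(\delta+|z-y|)^{-2}$. Lemma \ref{reg} gives
$$\LL_vL=\frac23\int v'\,d\ell\prec\delta^{1/3}.$$
By Green's formula, applied on smooth approximations of $\gamma$,
$$\LL_vA=\frac1{2i}\oint\bar z\,v'(z)\,dz=\frac{\bar p-\bar q}{2i}+\int_Uv'\,d^2z=\frac{\bar x-\bar y}{2i}+O_\prec(\delta).$$
This term is therefore
$$\frac1{2i}\int\partial_A\Phi\int\!\!\int k(|x-y|)\,n(dx)\,n(dy)\,d\mu^\#+O_\prec(\eta^{-C}\delta^{1/3}).$$
By Lemma \ref{mark}, used first at $x$ and then at $y$, we may replace each $n$ by $\ell$ averaged over discs of radius $\delta$. By dominated convergence, the limit is $\frac1{2i}\int L^2\partial_A\Phi\,d\mu^\#$, as required.

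By the symmetry between the dipoles, it remains to see that $\langle K\Phi\,\psi_y\,\LL_v\psi_x\rangle_1\to0$. Take $x=0$, $s=2|h|$ and $T=\eta^2/(2\delta)$. For almost every loop, the points closest to $p$ and $p'$ are unique. Then $\LL_v\psi_x$ is a linear function of the restriction of $v$ to $\gamma\cap B(0,s)$, of norm $O(1/\delta)$. Recall also that $v\prec1$. A contributing loop with no core at scale $s$, or with $\rho>T|h|$, has four crossings between the radii $s$ and $\eta^2/4$. These loops contribute $\prec\eta^{-C}\delta^{-5/3+35/12}$.

For the other loops, compute $v^\pm$ by following the segment $[p,p']$ from the base point until it meets $\gamma$, and then the core. On $\gamma\cap B(0,s)$ we find
$$v=v_0+\frac{h}{\pi i(y-x)}+O(\delta^2/\eta^2),\qquad
v_0(z)=\frac1{2\pi i}\Big(\int_{p'}^z\frac{dw}{w-p}-\int_p^z\frac{dw}{w-p'}\Big).$$
The error term contributes $\prec\eta^{-C}\delta$. So does the constant term: we restore the loops just discarded, use $\LL_1\psi_x=-\partial_x\psi_x$, and integrate by parts in $x$.

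Let $O$ be the average of $\LL_{v_0}\psi_x\,1_{\{\rho\le T|h|\}}$ over the direction of $h$. It is a function of the core. Reversing the loop and changing $h$ into $-h$ preserves $\psi_x$ and changes the sign of $v_0$, so $O$ is odd. Apply the second formula of Proposition \ref{expand} with $\Theta=\Phi\int K(-y)\,n(dy)$. The product $O\rho$ is invariant under joint dilation of $h$ and of the core. Thus the main term is the same for $|h|=\delta$ and for $|h|=2\delta$, and it cancels exactly because $m$ has mass zero. By (\ref{tail}), the error is
\begin{equation}\label{err}
\prec\eta^{-C}\delta^{-5/3}\sum_{\rho\ge\delta\ {\rm dyadic}}(\delta/\rho)^{35/12}\rho^2\prec\eta^{-C}\delta^{1/3}.
\end{equation}

\subsection{The two-loop terms}

We show that $\langle\varsigma K\LL^{(1)}\Psi\rangle_2\to-\pi\int\!\!\int\tilde\Phi\,d\nu\,d\nu$. Together with (\ref{exact}), this gives (\ref{quad}). Translating one loop does not change $\Phi$, and $(\LL^{(1)}+\LL^{(2)}+\partial_x)\psi_x=0$. Integration by parts in $x$ yields
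\begin{equation}\label{three}
\langle\varsigma K\LL^{(1)}\Psi\rangle_2=\langle\varsigma\,\partial K\,\Psi\rangle_2-\langle\varsigma K\Phi\,\psi_y\,\LL^{(2)}\psi_x\rangle_2+\langle\varsigma K\Phi\,\psi_x\,\LL^{(1)}\psi_y\rangle_2 .
\end{equation}
In all these terms, the disc of radius $\delta/4$ around $p$ or $p'$ lies between the two loops, so Lemma \ref{arm} applies.

\medbreak\noindent{\em The last two terms.}
They are of the same form, so we consider the first. Take $x=0$. Both loops meet $B(0,2|h|)$. Let $s$ be the smallest number $2^j|h|$, $j\ge1$, such that $\gamma_1\subset B(0,s)$, and consider the core of $\gamma_2$ at scale $s$. There are four crossings between the radii $2|h|$ and $s/2$, and again between $s$ and $\rho/2$. So the pairs with $\rho\ge r$ have measure $\prec(\delta/r)^{35/12}$. As before, we may keep only the pairs that have a core with $\rho\le T|h|$.

For these pairs, $\psi_y$ depends on $\gamma_2$ alone. We may also evaluate $\Phi$ on $\gamma_2$ alone. This changes it by $O_\prec(s^{4/3})$, and only when $\gamma_2$ reaches a fixed distance, so the cost is
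$$\prec\eta^{-C}\delta^{-5/3}\sum_s(\delta/s)^{35/12}s^{2/3}s^{4/3}\prec\eta^{-C}\delta^{1/3}.$$
For each $s$, integrate $\varsigma\,\LL^{(2)}\psi_x\,1_{\{\rho\le T|h|\}}$ over $\gamma_1$ and over the direction of $h$. This gives a function of the core. It is odd, because reversing both loops changes the sign of $\varsigma$. We apply Proposition \ref{expand} and sum over $s$. The main terms again do not depend on $|h|$, by scale invariance, and they cancel. The error is bounded as in (\ref{err}). Thus the last two terms of (\ref{three}) tend to zero.

\medbreak\noindent{\em The near part of $\partial K$.}
Let $t_0=\eta^{7/10}$. One of the loops has a diameter bounded from below. If both diameters exceed $t_0$, we apply Lemma \ref{arm} with two crossings from $\delta$ to $\eta$ around each of $x$ and $y$, four crossings from $\eta$ to $t_0$, and two from $t_0$ to a constant. These pairs contribute
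$$\prec\delta^{-4/3}(\delta/\eta)^{4/3}(\eta/t_0)^{35/12}\,t_0^{2/3}=\eta^{1/120}.$$
By symmetry, we may now suppose that $\diam\gamma_1\le t_0$. Under $\psi_x\,|m|(dh)\,\mu(d\gamma_1)$, the loops with diameter of order $t$ have mass $O(t^{-2/3})$. Evaluating $\Phi$ on $\gamma_2$ alone therefore costs $\prec t_0^{2/3}$. Taking $y=0$, we are left with $\int O\,\Phi\,\mu(d\gamma_2)$, where
$$O=\int m(dh')\,m(dh)\int_{|x|\le2\eta}\partial K(x)\,d^2x\int_{\diam\gamma_1\le t_0}\varsigma\,\psi_x\psi_y\,\mu(d\gamma_1).$$
This is a rotation-invariant function of the core of $\gamma_2$ at scale $s=2t_0$. We claim that
\begin{equation}\label{near}
O\prec\eta^{-2/3}\delta^{-2/3}\,1_{\{\dist(0,\gamma_2)\le2\delta\}}.
\end{equation}
Indeed, if $\dist(x,\gamma_2)>10\diam\gamma_1$, then $\psi_x$ and $\psi_y$ can be computed from $\gamma_1$ and $\gamma_2$ separately, and
$$\varsigma=1_{\{A(\gamma_1)>0,\ x\notin U_2\}}-1_{\{A(\gamma_1)<0,\ x\in U_2\}} .$$
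Use these expressions for all $\gamma_1$. For fixed $h'$, Lemma \ref{reg} shows that the error is
$$\prec\sum_{\delta/4\le t\le t_0\ {\rm dyadic}}t^{-2/3}\min(1,t/\eta)^{2/3}\prec\eta^{-2/3}.$$
For each orientation of $\gamma_1$, the integral $\int\psi(x,h)\,\mu(d\gamma_1)$ is finite and does not depend on $h$, so its $m$-integral is zero. Restricted to $\diam\gamma_1\le t_0$, this $m$-integral is therefore $O(t_0^{-2/3})$. This proves (\ref{near}).

The cores that meet $\overline B(0,2\delta)$ and have $\rho\ge r$ have mass $\prec(\delta/s)^{2/3}(s/r)^{35/12}$. We apply the first formula of Proposition \ref{expand} with $\Theta=\Phi(A,L)$. The loops to which it does not apply contribute $\prec\eta^{-2/3}s^{9/4}$. The terms $c_\pm$ vanish by rotation invariance, and $c_0\prec\delta$ because $\int\Phi\,d\nu=0$. The error is $\prec\eta^{-2/3}s=2\eta^{1/30}$. So the near part tends to zero.

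\medbreak\noindent{\em The far part of $\partial K$.}
On the support of $\Phi$ both loops have bounded length, and hence diameter $\prec1$. Since $|x-y|\ge1/\eta$, they do not interact, and $\varsigma\Phi$ vanishes unless both are counterclockwise. Let $\nu_\delta$ be the image under $\zeta$ of the signed measure $(\int\psi(0,h)m(dh))\,d\mu$ on counterclockwise loops. As we have just seen, it has total mass zero. Up to a negligible error, the far part is therefore
$$-\pi\int\!\!\int\Phi(\zeta_1+\zeta_2)\,d\nu_\delta\,d\nu_\delta=-\pi\int\!\!\int\tilde\Phi\,d\nu_\delta\,d\nu_\delta .$$
Let $w(\zeta)=\min(1,A+L)$, so that $|\tilde\Phi|\le Cw(\zeta_1)w(\zeta_2)$. By the moment bounds of Lemma \ref{reg}, the loops with diameter in $[t,2t]$ contribute $O(\min(t^{2/3},t^{-2/3}))$ to $w|\nu_\delta|$, with a density that is bounded in $L^2(\mu^\#)$ uniformly in $\delta$. So the measures $w|\nu_\delta|$ are bounded and tight on $(0,\infty)^2$. By Lemma \ref{mark}, $\nu_\delta$ converges to $\nu$ on smooth functions with compact support. Hence $w\nu_\delta\otimes w\nu_\delta$ converges weakly to $w\nu\otimes w\nu$, and the far part tends to $-\pi\int\!\!\int\tilde\Phi\,d\nu\,d\nu$. This completes the proof of Proposition \ref{ric}.
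\qed

\subsection{Moments}

\noindent{\bf Proof of Theorem \ref{main}.}
By scaling, the $L$-marginal of $\nu$ is $bL^{-3/2}dL$, and the conditional law of $A/L^{3/2}$ does not depend on $L$. Its moments $M_n$ are finite by Lemma \ref{reg}.

Let $n\ge1$ and $\phi\in C_c^\infty(0,\infty)$. Equation (\ref{quad}) extends to $\Phi=A^n\phi(L)$ by dominated convergence, since cutting off $A^n$ near zero and infinity leaves its derivative bounded by $CA^{n-1}$. Put $a_j=(3j-1)/2$. The left-hand side of (\ref{quad}) is $nbM_{n-1}\int L^{a_{n-1}}\phi\,dL$. The double integral is
$$b^2\sum_{j=0}^n\binom njM_jM_{n-j}\frac{\Gamma(a_j)\Gamma(a_{n-j})}{\Gamma(a_{n-1}+1)}\int L^{a_{n-1}}\phi\,dL .$$
For $j=0$ and $j=n$, the subtracted terms in $\tilde\Phi$ give precisely the analytic continuation of the Beta integral to $a_0=-1/2$. The numbers $w_n=M_n\Gamma(a_n)/n!$ thus satisfy
$$a_{n-1}w_{n-1}=-2\pi\lambda b\sum_{j=0}^nw_jw_{n-j},\qquad w_0=-2\sqrt\pi ,$$
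and this recursion determines them. On the other hand, Tak\'acs' formula \cite{Ta,Ja} states that $\E[{\cal B}^n]=4\sqrt\pi\,2^{-n/2}n!\,K_n/\Gamma(a_n)$, where
$$a_{n-1}K_{n-1}=-2\sum_{j=0}^nK_jK_{n-j},\qquad K_0=-1/2 .$$
Comparing the two, we get $w_n=4\sqrt\pi\,K_n(4\pi^{3/2}\lambda b)^{-n}$, that is,
$$M_n=\big((2\pi)^{3/2}\lambda b\big)^{-n}\,\E[{\cal B}^n].$$
Since ${\cal B}$ has Gaussian tails, it is determined by its moments.

It remains to see that $\lambda=1$. As $\E[{\cal B}]=\sqrt{\pi/8}$, the scale-invariant measure $A\,d\mu^\#$ has the $L$-marginal $dL/(8\pi\lambda L)$. By \cite{GT}, the filled Brownian loop of duration $t$ has mean area $\pi t/5$, so the $t$-marginal of the same measure is
$$\frac5{6\pi}\cdot\frac{\pi t}5\cdot\frac{dt}{2\pi t^2}=\frac{dt}{12\pi t}.$$
Under dilations, $t$ scales like $L^{3/2}$. Hence $1/(8\pi\lambda)=(3/2)/(12\pi)$, and $\lambda=1$.

Finally, (\ref{airy}) is a rescaling of the classical identity (see \cite{Ja})
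$$\int_0^\infty\big(1-e^{-sl}\,\E[e^{-l^{3/2}{\cal B}}]\big)\frac{dl}{\sqrt{2\pi l^3}}=-\partial_s\log\Ai(2^{1/3}s).$$
\qed

\section{Remarks}

Let us end with a few comments on the scope of the argument.

\begin{itemize}
\item
For lattice polygons, the Airy law is now reduced to the identification of the scaling limit. If uniform self-avoiding polygons with $n$ steps, suitably rescaled and taken modulo translations, converge as curves to the SLE$_{8/3}$ loop of given length, then their areas converge to a multiple of ${\cal B}$.

\item
In the language of conformal field theory, the contact force of Section 3 is a four-leg field of spin one and dimension $35/12+1/12=3$. Its weights $(2,1)$ are those of $\bar\partial T$, where $T$ is the stress tensor, and they appear in the spectrum of \cite{DSZ}. The identities of \cite{FW} say that the total stress tensor is conserved. Proposition \ref{ward} describes how stress passes from one strand to another.

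\item
The value $\kappa=8/3$ is used in an essential way. Two SLE$_{8/3}$ loops interact only by avoiding each other, which is why the two-loop side can be integrated exactly.

\item
The right-hand side of (\ref{airy}) continues meromorphically in $s$, with simple poles at the zeros of the Airy function. The first of them is the branched polymer singularity from which Cardy's argument \cite{Ca2} starts. Here it is a consequence of conformal restriction.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{ACSW} M. Ang, G. Cai, X. Sun, B. Wu, Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond, arXiv:2107.01788.

\bibitem{BJ} G. Baverez, A. Jego, The CFT of SLE loop measures and the Kontsevich--Suhov conjecture, arXiv:2407.09080.

\bibitem{BI} D. Brydges, J. Imbrie, Branched polymers and dimensional reduction, Ann. of Math. 158 (2003).

\bibitem{CJSW} G. Cai, S. Jin, X. Sun, B. Wu, Correlation functions of 2D critical models via a KPZ relation for conformal blocks, arXiv:2611.32485.

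\bibitem{Ca1} J. Cardy, Mean area of self-avoiding loops, Phys. Rev. Lett. 72 (1994).

\bibitem{Ca2} J. Cardy, Exact scaling functions for self-avoiding loops and branched polymers, J. Phys. A 34 (2001).

\bibitem{CP} A. Chavez, D. Pickrell, Werner's measure on self-avoiding loops and welding, SIGMA 10 (2014).

\bibitem{DSZ} P. Di Francesco, H. Saleur, J.-B. Zuber, Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models, J. Stat. Phys. 49 (1987).

\bibitem{Du} J. Dub\'edat, Commutation relations for Schramm--Loewner evolutions, Comm. Pure Appl. Math. 60 (2007).

\bibitem{FW} R. Friedrich, W. Werner, Conformal restriction, highest-weight representations and SLE, Comm. Math. Phys. 243 (2003).

\bibitem{GT} C. Garban, J. Trujillo Ferreras, The expected area of the filled planar Brownian loop is $\pi/5$, Comm. Math. Phys. 264 (2006).

\bibitem{GQW} M. Gordina, W. Qian, Y. Wang, Infinitesimal conformal restriction and unitarizing measures for Virasoro algebra, J. Math. Pures Appl. (2025).

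\bibitem{HL} V.O. Healey, G.F. Lawler, $N$-sided radial Schramm--Loewner evolution, Probab. Theory Related Fields 181 (2021).

\bibitem{HPW} C. Huang, E. Peltola, H. Wu, Multiradial SLE with spiral: resampling property and boundary perturbation, arXiv:2509.22045.

\bibitem{Ja} S. Janson, Brownian excursion area, Wright's constants in graph enumeration, and other Brownian areas, Probab. Surveys 4 (2007).

\bibitem{KW} R. Kenyon, P. Winkler, Branched polymers, Amer. Math. Monthly 116 (2009).

\bibitem{KL} M. Kozdron, G.F. Lawler, The configurational measure on mutually avoiding SLE paths, Fields Inst. Commun. 50 (2007).

\bibitem{LR} G.F. Lawler, M. Rezaei, Minkowski content and natural parameterization for the Schramm--Loewner evolution, Ann. Probab. 43 (2015).

\bibitem{LSW2} G.F. Lawler, O. Schramm, W. Werner, Values of Brownian intersection exponents II: Plane exponents, Acta Math. 187 (2001); III: Two-sided exponents, Ann. Inst. H. Poincar\'e Probab. Statist. 38 (2002).

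\bibitem{LSWa} G.F. Lawler, O. Schramm, W. Werner, Analyticity of intersection exponents for planar Brownian motion, Acta Math. 189 (2002).

\bibitem{LSWr} G.F. Lawler, O. Schramm, W. Werner, Conformal restriction: the chordal case, J. Amer. Math. Soc. 16 (2003).

\bibitem{LW} G.F. Lawler, W. Werner, The Brownian loop soup, Probab. Theory Related Fields 128 (2004).

\bibitem{RZ} M. Rezaei, D. Zhan, Higher moments of the natural parameterization for SLE curves, Ann. Inst. H. Poincar\'e Probab. Statist. 53 (2017).

\bibitem{Ri1} C. Richard, Area distribution of the planar random loop boundary, J. Phys. A 37 (2004).

\bibitem{Ri2} C. Richard, Limit distributions and scaling functions, arXiv:0704.0716.

\bibitem{RGJ} C. Richard, A.J. Guttmann, I. Jensen, Scaling function and universal amplitude combinations for self-avoiding polygons, J. Phys. A 34 (2001).

\bibitem{Ta} L. Tak\'acs, A Bernoulli excursion and its various applications, Adv. Appl. Probab. 23 (1991).

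\bibitem{WeG} W. Werner, Girsanov's transformation for SLE$(\kappa,\rho)$ processes, intersection exponents and hiding exponents, Ann. Fac. Sci. Toulouse 13 (2004).

\bibitem{We} W. Werner, The conformally invariant measure on self-avoiding loops, J. Amer. Math. Soc. 21 (2008).

\bibitem{Zhol} D. Zhan, Optimal H\"older continuity and dimension properties for SLE with Minkowski content parametrization, Probab. Theory Related Fields 175 (2019).

\bibitem{Ztwo} D. Zhan, Two-curve Green's function for 2-SLE: the interior case, Comm. Math. Phys. 375 (2020).

\bibitem{Zloop} D. Zhan, SLE loop measures, Probab. Theory Related Fields 179 (2021).

\bibitem{Zexp} D. Zhan, Exponential integrability of SLE Minkowski content, arXiv:2611.34878.

\end{thebibliography}

\end{document}
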